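# Half of the Dirichlet $L$-functions to any large modulus do not vanish at the central point

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove unconditionally that, for every large $q\not\equiv2\pmod 4$, at least $1/2-o(1)$ of the primitive characters $\chi$ mod $q$ satisfy $L(1/2,\chi)\ne0$. The previous records were $3/8$ for general moduli, $5/13$ for primes, and $2/5$ for certain special moduli. The main ingredient is a power saving over the Pólya–Vinogradov bound for bilinear forms in the Kloosterman sums $S(u,\bar v;q)$, for all lengths up to $q^{1-\delta}$.

## 1. Introduction

It is conjectured that $L(1/2,\chi)\neq0$ for every primitive Dirichlet character. Balasubramanian and Murty [BM] obtained the first positive proportion for an individual modulus. The later unconditional proportions, each up to $o(1)$, are as follows.

| Work | Moduli | Proportion |
|---|---|---|
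| Iwaniec–Sarnak [IS], Michel–VanderKam [MV] | all | $1/3$ |
| Bui [Bu] | all | $0.3411$ |
| Khan–Ngo [KN] | prime | $3/8$ |
| Khan–Milićević–Ngo [KMN] | prime | $5/13$ |
| Qin–Wu [QW] | all | $7/19$ |
| Durkan–Pearce-Crump [DP] | all | $3/8$ |
| [DP] | powerful part at most $q^{1/2}$ | $5/13$ |
| [DP] | powerful part has a divisor $q^{1/3+o(1)}$ | $2/5$ |

The proportion $1/2$ was known under the generalised Riemann hypothesis [Mu], and on average over $q$ (see [CM]). With both that hypothesis and an average over $q$, one obtains $0.51$ [DPR]. We prove $1/2$ unconditionally for every large modulus.

For $j\in\{0,1\}$, let $\mathcal X_j(q)$ be the set of primitive characters mod $q$ with $\chi(-1)=(-1)^j$.

**Theorem 1.** *For every $\varepsilon>0$, every sufficiently large $q\not\equiv2\pmod4$ and each $j\in\{0,1\}$,*
$$\#\{\chi\in\mathcal X_j(q):L(1/2,\chi)\ne0\}\ge\left(\tfrac12-\varepsilon\right)\#\mathcal X_j(q).$$

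This follows from a new estimate for $S(a,b;q)=\sum_{x\bmod q}^{\times}e((ax+b\bar x)/q)$.

**Theorem 2.** *For every $\delta>0$ there is $\eta>0$ such that, for all $q$ and all complex numbers $a_u,b_v$,*
$$\sum_{\substack{|u|,|v|\le q^{1-\delta}\\(v,q)=1}}a_ub_v\,S(u,\bar v;q)\ll_\delta q^{1-\eta}\|a\|\,\|b\|.$$

The Pólya–Vinogradov bound is $q\|a\|\|b\|$. A power saving over it at length $q^z$ allows a Michel–VanderKam mollifier of total length $q^z$, and gives the proportion $z/(1+z)$. The records $3/8$, $5/13$ and $2/5$ correspond to $z=3/5$, $5/8$ and $2/3$. Theorem 2 allows every $z<1$.

**Method.** The kernel $S(u,\bar v;q)$ is invariant under $(u,v)\mapsto(lu,lv)$. One large singular value on a short interval therefore produces many on a slightly longer interval (§3). We rule this out by bounding the trace of a high power (§4). At primes exactly dividing $q$, this requires square-root cancellation in an exponential sum in many variables (§5). At higher prime powers, it requires a count of closed orbits of a random walk (§6).

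Comparing a trace with a multiplicity is an idea of Sarnak and Xue [SX], and §6 adapts the strategy of Bourgain and Gamburd [BG]. Trace expansions for the different kernel $S(u,v;q)$ were used by Pascadi and by Blomer and Pascadi; see [BP].

**Notation.** We write $e(x)=e^{2\pi ix}$, and $\|\cdot\|$ is the $\ell^2$ norm or the operator norm. The parameters $\delta,\varepsilon,k$ are fixed as $q\to\infty$. Implied constants, and constants called $C$, may depend on them. We often use $C^{\omega(q)}=q^{o(1)}$, where $\omega(q)$ is the number of primes dividing $q$.

## 2. Theorem 2 implies Theorem 1

Let $\mathbb E_\chi$ be the average over $\mathcal X_j(q)$, a set of size $q^{1-o(1)}$. Fix $0<\theta<1/2$ and put
$$M(\chi)=\sum_{m\le q^\theta}\frac{\mu(m)\chi(m)}{\sqrt m}\Big(1-\frac{\log m}{\theta\log q}\Big),\qquad Z=L(1/2,\chi)M(\chi).$$
The mollified moments of Iwaniec and Sarnak [IS] are
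$$\mathbb E_\chi Z=1+o(1),\qquad \mathbb E_\chi|Z|^2=1+\theta^{-1}+o(1).$$
For this form, in both parities, see [QW, §§2–3] and [DP, §4]. We shall prove
$$\mathbb E_\chi Z^2=1+o(1).\tag{1}$$
Then $\mathbb E_\chi(\operatorname{Re}Z)^2=1+1/(2\theta)+o(1)$. By Cauchy–Schwarz, $Z\neq0$ for a proportion at least $2\theta/(1+2\theta)-o(1)$ of the characters. Letting $\theta\to1/2$ gives Theorem 1.

Write $2\theta=1-3\delta$ and $M(\chi)^2=\sum_{m\le q^{1-3\delta}}b_m\chi(m)$, so that $b_1=1$ and $|b_m|\le d(m)/\sqrt m$. Let $g(\chi)$ be the Gauss sum. The approximate functional equation [IK, Theorem 5.3] gives
$$L(\tfrac12,\chi)^2=\sum_n\frac{d(n)\chi(n)}{\sqrt n}V\Big(\frac n{q^{1+2\delta}}\Big)+(-1)^j\frac{g(\chi)^2}q\sum_n\frac{d(n)\bar\chi(n)}{\sqrt n}V\Big(\frac n{q^{1-2\delta}}\Big).$$
Here $V$ depends only on $j$, decays rapidly, and satisfies $V(x)=1+O(x^{1/4})$. We truncate the two sums at $q^{1+5\delta/2}$ and $q^{1-3\delta/2}$ respectively. For $(a,q)=1$,
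$$\sum_{\chi\in\mathcal X_j(q)}\chi(a)=\frac12\sum_\pm(\pm1)^j\sum_{\substack{q_1q_2=q\\a\equiv\pm1\ (q_2)}}\mu(q_1)\varphi(q_2).\tag{2}$$

In the first sum, the term $mn=1$ contributes $1+o(1)$ to (1). By (2), the other terms contribute at most
$$q^{-1+o(1)}\sum_\pm\sum_{2\le a\le q^{2-\delta/2}}\frac{(q,a\mp1)}{\sqrt a}\le q^{-\delta/4+o(1)}.$$

For the second sum, open $g(\chi)^2=\sum_{x,y}\chi(xy)e((x+y)/q)$ and apply (2). If a prime $p$ divides $(q_1,q_2)$, the shift $x\mapsto x+q/p$ shows that the corresponding term vanishes. For $(mn,q)=1$, the Chinese remainder theorem then gives
$$\sum_{\chi\in\mathcal X_j(q)}g(\chi)^2\chi(m)\bar\chi(n)=\frac12\sum_\pm(\pm1)^j\sum_{\substack{q_1q_2=q\\(q_1,q_2)=1}}\mu(q_1)\varphi(q_2)\,S\big(\pm n,\overline{q_1^2m};q_2\big).$$
The coefficient sequences in $m$ and $n$ have norm $q^{o(1)}$.

If $q_1\le q^{\delta/2}$, then $n$ and $q_1^2m$ are at most $q_2^{1-\delta}$. By Theorem 2, this factorisation contributes at most $q^{-\eta+o(1)}$ to (1).

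If $q_1>q^{\delta/2}$, we use that the complete matrix $S(u,\bar v;q_2)$ has norm at most $q_2$. Each of $m,n$ meets a given class mod $q_2$ at most $q_1$ times. The bilinear form is therefore at most $q^{1+o(1)}$, and its contribution is at most $q^{o(1)}/q_1$. This proves (1). ∎

## 3. Amplification

A *system* mod $q$ is a finite-dimensional Hilbert space equipped with:

- a unitary representation $h\mapsto D_h$ of $\mathbb Z/q$;
- an operator $K$ with $\|K\|\le1$;
- unitary operators $U_l$, for primes $l\nmid q$, with $U_lK=KU_l$ and $D_hU_l=U_lD_{lh}$.

For $H\ge1$, let $P_H$ be the average of $D_h$ over the integers $|h|\le H$. Let $P_\infty$ be the average over $\mathbb Z/q$. For $H\le\infty$ put
$$T_H=P_HKP_H,\qquad A_H=T_HT_H^*,$$
so that $0\le A_H\le1$.

A vector has *frequency* $n$, where $|n|\le q/2$, if each $D_h$ multiplies it by $e(hn/q)$. The operator $U_l$ multiplies frequencies by $l$ mod $q$, and $P_\infty$ is the projection onto frequency $0$. On frequency $n$, the operator $P_H$ is a scalar in $[-1,1]$. This scalar is both $1+O(H|n|/q)$ and $O(q/(H|n|))$.

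**Lemma 3.** *Let $L\ge3$ and $H'=HL^3$. Suppose the set $\mathcal L$ of primes $l\le L$ with $l\nmid q$ is nonempty. Let $J$ be an orthogonal projection, let $\|f\|\le1$, and put $\phi=(P_{H'}-P_\infty)f$. Then*
$$\|P_{H'}K^*\phi\|^{2k}\ll_k\frac{\log q}{|\mathcal L|}\operatorname{tr}(JA_H^k)+\max_{l\in\mathcal L}\|(1-J)U_l\phi\|^2+L^{-2}.$$
*The same holds with $K^*$ and $A_H$ replaced by $K$ and $T_H^*T_H$.*

*Proof.* Let $\Pi$ project onto the frequencies $|n|\le q/(HL^2)$. Put $\psi=\Pi\phi$ and $\psi_l=U_l\psi$, so $\|\psi_l\|\le1$. We have $P_{H'}=O(1/L)$ on the kernel of $\Pi$, and $P_H=1+O(1/L)$ on the range of $U_l\Pi$. Hence $\|\phi-\psi\|\ll1/L$. Since $U_l$ commutes with $K^*$,
$$\|P_{H'}K^*\phi\|\le\|\Pi K^*\psi\|+O(1/L)\le\|T_H^*\psi_l\|+O(1/L).$$
By Jensen's inequality,
$$\|T_H^*\psi_l\|^{2k}\le\|A_H^{k/2}\psi_l\|^2\le2\|A_H^{k/2}J\psi_l\|^2+2\|(1-J)\psi_l\|^2 .$$

The frequencies of $\psi_l$ are nonzero integer multiples of $l$ of size at most $q/3$. Such an integer has $O(\log q)$ prime factors. Hence $\|\sum_lc_l\psi_l\|^2\ll\log q\sum_l|c_l|^2$ for all scalars $c_l$. It follows that
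$$\sum_{l\in\mathcal L}\|A_H^{k/2}J\psi_l\|^2\ll\log q\cdot\operatorname{tr}(JA_H^k).$$
Averaging over $l$ gives the first assertion. The second follows by exchanging $K$ and $K^*$. ∎

We shall combine Lemma 3 with the identity
$$T_{H'}-T_\infty=P_{H'}K(P_{H'}-P_\infty)+\big(P_\infty P_{H'}K^*(P_{H'}-P_\infty)\big)^*.\tag{3}$$
Taking $J=1$ and $L=q^{(\delta'-\delta)/3}$ gives the following.

**Corollary 4.** *Fix $\delta>0$, $\beta\ge0$ and $\delta'>\delta+3\beta$. If $\operatorname{tr}A_{q^\delta}^k\le q^{\beta+o(1)}$, then $\|T_{q^{\delta'}}-T_\infty\|\ll q^{-\eta}$. Here $\eta>0$ depends only on $k,\beta,\delta,\delta'$.*

## 4. The trace

Let $k\ge2$ and $\mathbf h=(h_1,g_1,\dots,h_k,g_k)\in\mathbb Z^{2k}$, with indices read mod $k$. Under $\mathbb P_H$ and $\mathbb E_H$ the entries are independent, and each is a sum of two independent uniform integers in $[-H,H]$. An entry lies in a given class mod $d$ with probability at most $2/\min(d,H)$. In any system,
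$$\operatorname{tr}A_H^k=\mathbb E_H\operatorname{tr}W(\mathbf h),\qquad W(\mathbf h)=D_{h_1}KD_{g_1}K^*\cdots D_{h_k}KD_{g_k}K^*.$$

The *Kloosterman system* is $\ell^2(\mathbb Z/q)$, with $D_h$ acting as multiplication by $e(hu/q)$, and $U_l$ induced by $u\mapsto lu$. We take
$$K(u,v)=q^{-1}S(u,\bar v;q)$$
for units $v$, and $K(u,v)=0$ otherwise. This $K$ is a product of two unitary Fourier transforms and two partial permutations, so $\|K\|\le1$.

Open the Kloosterman sums and sum over the variables attached to the $h_i$. This gives
$$\operatorname{tr}W(\mathbf h)=q^{-k}\sum_{x,v}e\Big(\frac{\Phi(x,v)}q\Big),\qquad \Phi=\sum_{i=1}^k\Big(g_iv_i+\frac1{v_i}\Big(\frac1{x_i}-\frac1{x_{i+1}+h_{i+1}}\Big)\Big),$$
where $x_i$, $x_i+h_i$ and $v_i$ are units mod $q$. Thus $\operatorname{tr}W(\mathbf h)=\prod_{p^m\|q}\Theta_{p^m}$. Here $\Theta_{p^m}$ is the same expression mod $p^m$, with $\Phi$ multiplied by a unit $c$. It is the trace of a contraction on $\ell^2(\mathbb Z/p^m)$, so $|\Theta_{p^m}|\le p^m$.

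The critical points of $\Phi$ are the solutions of
$$v_ix_i^2=v_{i-1}(x_i+h_i)^2,\qquad g_iv_i^2=\frac1{x_i}-\frac1{x_{i+1}+h_{i+1}}.\tag{4}$$
On $X(N)=\mathbb Z/N\times(\mathbb Z/N)^\times$ define
$$\alpha_h(x,u)=(x+h,u),\qquad\tau(x,u)=(x^3u^2,x^{-2}u^{-1}),\qquad\beta_g=\tau^{-1}\alpha_g\tau .$$
The map $\tau$ is defined only where $x$ is a unit, and it is a bijection of that subset. Put
$$w_{\mathbf h}=\alpha_{h_1}\beta_{g_1}\cdots\alpha_{h_k}\beta_{g_k},$$
and let $\operatorname{Fix}_N(\mathbf h)$ be the number of fixed points of this partial map on $X(N)$.

With $u_i=v_i^{-1}x_i^{-2}$, the equations (4) say that $\beta_{g_i}\alpha_{h_{i+1}}(x_{i+1},u_{i+1})=(x_i,u_i)$. So $\operatorname{Fix}_N(\mathbf h)$ is the number of critical points of $\Phi$ mod $N$.

**Lemma 5.** *Let $m\ge2$. For odd $p$ we have $|\Theta_{p^m}|\le\operatorname{Fix}_{p^{\lceil m/2\rceil}}(\mathbf h)$. Also $|\Theta_{2^m}|\le2^k\operatorname{Fix}_{2^{\lfloor m/2\rfloor}}(\mathbf h)$.*

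*Proof.* Let $a=\lfloor m/2\rfloor$. Split the variables into classes $z$ mod $p^a$ and apply Taylor's formula. A class contributes $0$ unless $\nabla\Phi(z)\equiv0\pmod{p^a}$.

For even $m$, a critical class contributes a number of modulus $1$. For odd $m$, its contribution has modulus
$$p^{-k}\Big|\sum_{t\in\mathbb F_p^{2k}}e\Big(\frac{c\,(p^{-a}\nabla\Phi(z)\cdot t+Q_z(t))}p\Big)\Big|,$$
where $Q_z$ is the quadratic Taylor term. For $p=2$ this is at most $2^k$. For odd $p$ it is the square root of the number of critical points of the quadratic polynomial in $t$. These correspond exactly to the critical points of $\Phi$ mod $p^{a+1}$ above $z$. ∎

Call an index $j$ *isolated* mod $p$ if $p$ divides none of
$$g_j,\qquad h_{j+1}+\dots+h_{j+m},\qquad h_{j-m+1}+\dots+h_j\qquad(1\le m<k).$$
An odd prime is *good* for $\mathbf h$ if two cyclically consecutive indices are isolated, and *bad* otherwise. Let $\mathfrak b(\mathbf h)$ be the product of the bad odd primes dividing $q$.

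**Lemma 6.** *If $0<\delta\le1$ and $H=q^\delta$, then $\mathbb E_H\,\mathfrak b^{\delta k/4}\le q^{o(1)}$.*

*Proof.* If $p$ is bad, at least $k/2$ indices are not isolated. Each such index $j$ either has $p\mid g_j$, or is an endpoint $i$ or $i'$ of a form $h_{i+1}+\dots+h_{i'}$ that vanishes mod $p$, with $0<i'-i<k$.

The linear map $h_m\mapsto e_m-e_{m-1}$ into $\mathbb F_p^k$ sends this form to $e_{i'}-e_i$. A family of such vectors involving $n$ indices has rank at least $n/2$. So at least $r=\lceil k/4\rceil$ of the vanishing forms are independent over $\mathbb F_p$.

Let $d\mid q$ be odd and squarefree. There are at most $C^{\omega(d)}$ ways to choose $r$ independent forms for each $p\mid d$. Put each of these linear systems in echelon form. Given the preceding entries, the $m$th entry of $\mathbf h$ is then determined modulo some $d_m\mid d$, where $\prod_md_m=d^r$. Since $\min(d_m,H)\ge d_m^\delta$, we obtain
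$$\mathbb P_H(d\mid\mathfrak b)\ll C^{\omega(d)}d^{-\delta r}.$$
Multiply by $d^{\delta k/4}$ and sum over $d$. ∎

**Lemma 7.** *If $p$ is good, then $\operatorname{Fix}_p(\mathbf h)\ll_k1$.*

*Proof.* By Bézout's theorem it suffices to show that the solution set of (4) over $\overline{\mathbb F}_p$ contains no curve. Suppose it does, and adjoin $r_0=v_0^{-1/2}$ to the function field of the curve. For $i\in\mathbb Z$, define $r_i$ and $\xi_i$ recursively by
$$\xi_i=\frac{r_i}{x_i}=\frac{r_{i-1}}{x_i+h_i}.$$
Then $r_i^2=1/v_i$, and (4) gives
$$r_{i-1}-r_i=h_i\xi_i,\qquad\xi_i-\xi_{i+1}=g_ir_i^{-3},\qquad(r_{i+k},\xi_{i+k})=\pm(r_i,\xi_i),\tag{5}$$
with one sign for all $i$.

We claim that $r_j$ is constant whenever $j$ is isolated. If not, there is a place with $|r_j|<1$. Then one of $|\xi_j|,|\xi_{j+1}|$ is at least $|r_j|^{-3}$. The substitution $(r_i,\xi_i)\mapsto(r_{-i},-\xi_{1-i})$ preserves the form of (5). We may therefore assume that $\xi=\xi_{j+1}$ satisfies $|\xi|\ge|r_j|^{-3}$.

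Write $a\approx b$ for $|a-b|\le|\xi|^{-3}$. By induction, for $1\le m\le k$,
$$\xi_{j+m}\approx\xi,\qquad r_{j+m}\approx r_j-(h_{j+1}+\dots+h_{j+m})\xi .$$
Indeed, for $m<k$ the partial sum is nonzero, so $|r_{j+m}|=|\xi|$ and hence $\xi_{j+m+1}\approx\xi_{j+m}$.

Now take $m=k$. If the sign in (5) is $+$, then $\xi_j\approx\xi_{j+1}$, which contradicts $|g_jr_j^{-3}|>1$. If the sign is $-$, then $2r_j\approx(h_1+\dots+h_k)\xi$. This is impossible: the right side has absolute value $0$ or $|\xi|>1$, while $|\xi|^{-3}<|2r_j|<1$. The claim follows.

If $j$ and $j+1$ are isolated, then $r_j,r_{j+1}$ are constant and $h_{j+1}\ne0$. By (5), all the $r_i$ and $\xi_i$ are constant, a contradiction. ∎

The following two estimates are proved in §5 and §6.

**Proposition 8.** *If $p\,\|\,q$ is good, then $\Theta_p\ll_k1$.*

**Proposition 9.** *For every $\delta>0$ and every fixed $k\ge k(\delta)$, we have $\mathbb E_{q^\delta}\operatorname{Fix}_\rho(\mathbf h)\le q^{o(1)}$, uniformly for $\rho\mid q$.*

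*Proof of Theorem 2.* We may assume that $\delta<1$ and $q$ is large. By Lemma 5 and Proposition 8, there is $\rho\mid q$, independent of $\mathbf h$, such that
$$|\operatorname{tr}W(\mathbf h)|\le q^{o(1)}\,\mathfrak b(\mathbf h)\operatorname{Fix}_\rho(\mathbf h).$$
Also $|\operatorname{tr}W(\mathbf h)|\le q$. Take $H=q^{\delta/8}$, $\beta=\delta/10$ and $k$ large. Lemma 6 and Proposition 9 give
$$\operatorname{tr}A_H^k\le q^{\beta+o(1)}\,\mathbb E_H\operatorname{Fix}_\rho+q\,\mathbb P_H(\mathfrak b>q^\beta)\le q^{\beta+o(1)}.$$

In the Kloosterman system $T_\infty=0$, because $0$ is not a unit. Corollary 4 therefore gives $\|P_{H'}KP_{H'}\|\ll q^{-\eta}$ for $H'=q^{\delta/2}$. On vectors supported in $|u|\le q^{1-\delta}$ we have $P_{H'}=1+O(q^{-\delta/2})$. The theorem follows. ∎

## 5. Prime moduli: proof of Proposition 8

Let $\mathbb F$ be a finite field of odd characteristic, with a nontrivial additive character $\psi$. Over extensions of $\mathbb F$ we use $\psi\circ\operatorname{Tr}$. We need three results on $\ell$-adic sheaves.

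**(a)** [Ka, §§4.1, 10.4] The Kloosterman sheaf $\mathcal K$ on $\mathbb G_m$ is lisse of rank $2$ and pure of weight $1$. Its trace function is $-\sum_{v\ne0}\psi(v+\lambda/v)$. It is unipotent at $0$. At $\infty$ it is, geometrically, the direct image of $\mathcal L_{\psi(2s)}\otimes\mathcal L_{\chi_2(s)}$ under $s\mapsto s^2$, where $\chi_2$ is the quadratic character. In particular it is totally wild at $\infty$.

**(b)** [De] The functors $R^mf_!$ send mixed sheaves of weight at most $w$ to mixed sheaves of weight at most $w+m$. The irreducible constituents of a mixed lisse sheaf on a smooth curve are pure of integer weight.

**(c)** [SFFK, §§6–7] Consider a complex on $\mathbb A^1$ obtained from Artin–Schreier sheaves by boundedly many tensor products, pullbacks and functors $Rf_!$, using varieties and maps of bounded dimension and degree. Its cohomology sheaves have bounded stalk dimensions, Swan conductors and numbers of singular points, uniformly in $\mathbb F$.

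### 5.1. A tameness lemma

Let $r\ge1$, and let $y_0,\dots,y_{r+1}$ be Möbius transformations with poles $t_0,\dots,t_{r+1}\in\mathbb P^1$. For $1\le i\le r$, let $\mathcal K_i$ be one of the following sheaves on $\mathbb A^1$:

- the pullback of $\mathcal K$ by $\lambda\mapsto g\lambda$ with $g\neq0$, extended by zero;
- the constant sheaf;
- the skyscraper sheaf at $0$.

Use coordinates $z_0,\dots,z_r$ on $(\mathbb P^1)^{r+1}$. Let $\mathcal E_i$ be the pullback of $\mathcal K_i$ by $y_i(z_{i-1})-y_i(z_i)$, extended by zero from $\{z_{i-1},z_i\ne t_i\}$. Put $\mathcal E=\bigotimes_i\mathcal E_i$. Define
$$\lambda=y_{r+1}(z_r)-y_0(z_0)\quad\text{on}\quad V=\{z_0\ne t_0,\ z_r\ne t_{r+1}\}.$$

**Lemma 10.** *If $t_0,t_{r+1}\notin\Sigma=\{t_1,\dots,t_r\}$, then every $R^m\lambda_!\mathcal E$ is tame at $\infty$.*

*Proof.* Work over $\overline{\mathbb F}$. Let $\mathcal S\subset(\mathbb P^1)^3$ be the closure of the graph of $(z_0,z_r)\mapsto\lambda$, and put $\overline V=\mathcal S\times(\mathbb P^1)^{r-1}$. Over $\lambda\ne\infty$, the complement of $V$ is the constant family $\{z_0=t_0,\ z_r=t_{r+1}\}$, which contributes constant sheaves. So we may replace $V$ by $\overline V$.

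By proper base change, it suffices to show that wild inertia acts trivially on the stalks of the nearby cycles of $\mathcal E$ along $\lambda=\infty$. This property is stable under cones, because wild inertia is a pro-$p$ group. Fix a closed point $(a_0,\dots,a_r)$ of that fibre, so that $a_0=t_0$ or $a_r=t_{r+1}$. We work on the strict henselisation there.

Let $I=\{i:a_i\in\Sigma\}$. Each $\mathcal E_i$ has one of two forms.

1. Suppose $a_{i-1}=a_i\notin\Sigma$. By unipotence at $0$, the sheaf $\mathcal E_i$ is obtained by shifts and cones from the constant sheaf and the constant sheaf on $\{z_{i-1}=z_i\}$.
2. In every other case, $\mathcal E_i$ is pulled back from the coordinates indexed by $I$.

The second assertion is clear if $a_{i-1}=a_i\in\Sigma$. If $a_{i-1}\ne a_i$ and neither equals $t_i$, then $\mathcal E_i$ is constant. If exactly one equals $t_i$, only the Kloosterman sheaf needs comment. Its argument is then $s_0^2+\phi$, where $\phi$ is regular and $s_0^2=\pm gy_i$ depends only on the coordinate near $t_i$. On the double cover, put $s=s_0\sqrt{1+\phi/s_0^2}$. Then $s-s_0$ is regular and $s/s_0$ is a unit. By (a), replacing $\phi$ by $0$ does not change the sheaf.

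We may therefore replace $\mathcal E$ by a sheaf $\mathcal F$ pulled back from the coordinates indexed by $I$, restricted to a subvariety $D$. Here $D$ is defined by some of the equations $z_{i-1}=z_i$ with $i-1,i\notin I$.

If all $r$ equations occur, then $I=\emptyset$, and the generic fibre of $\overline V\cap D$ is finite of degree at most $2$. It is tame because the characteristic is odd.

Otherwise $\overline V\cap D=\mathcal S\times(\mathbb P^1)^n$ for some $n$. The coordinates indexed by $I\setminus\{0,r\}$ are among the last $n$. There are two cases.

- Suppose $a_0=t_0$ and $a_r\ne t_{r+1}$. Then $0\notin I$, and $(1/\lambda,z_r)$ are local coordinates on $\mathcal S$. The family and the sheaf are constant in $1/\lambda$, so inertia acts trivially. The case $a_0\ne t_0$, $a_r=t_{r+1}$ is symmetric.
- Suppose $a_0=t_0$ and $a_r=t_{r+1}$. Then $0,r\notin I$. By the Künneth formula [Il, Théorème 4.7], the nearby cycles are the external product of $\mathcal F$ with the nearby cycles of the constant sheaf on $\mathcal S$. Put $x=1/y_0(z_0)$, $x'=1/y_{r+1}(z_r)$ and $\epsilon=1/\lambda$. Then $\mathcal S$ has equation $(x+\epsilon)(x'-\epsilon)=-\epsilon^2$. This is a semistable curve, so its nearby cycles are tame. ∎

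### 5.2. Cyclic traces

For $g\in\mathbb F$ put
$$m_g(\lambda)=|\mathbb F|^{-1}\sum_{v\ne0}\psi(gv+\lambda/v).$$
Define $M_g$ on $\ell^2(\mathbb P^1(\mathbb F))$ by $M_g(y,y')=m_g(y-y')$, with zero row and column at $\infty$. Fourier transformation shows that $\|M_g\|\le1$. Also $M_g^*=M_{-g}$.

We identify $\gamma\in\mathrm{PGL}_2(\mathbb F)$ with its permutation matrix. For $k\ge2$ consider
$$\Theta=\operatorname{tr}(M_{g_1}\gamma_1\cdots M_{g_k}\gamma_k).$$
Call $j$ *isolated* if $g_j\ne0$ and none of the cyclic products $\gamma_j\cdots\gamma_{j+m-1}$ and $\gamma_{j-m}\cdots\gamma_{j-1}$, for $1\le m<k$, fixes $\infty$.

**Lemma 11.** *If one index is isolated, then $\Theta\ll_k|\mathbb F|^{1/2}$. If two are isolated, then $\Theta\ll_k1$.*

*Proof.* Rotate the indices so that $k$ is isolated. Put $r=k-1$ and $\gamma_0=\gamma_k$. For $0\le i\le k$ let
$$\Gamma_i=\gamma_0\cdots\gamma_{i-1},\qquad y_i=\Gamma_i^{-1},\qquad t_i=\Gamma_i\infty.$$
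Isolation of $k$ gives the hypothesis of Lemma 10. With $B=\gamma_0M_{g_1}\gamma_1\cdots M_{g_r}\gamma_r$, we have $\Theta=\sum_{\lambda\in\mathbb F}G(\lambda)m_{g_k}(\lambda)$, where
$$G(\lambda)=\sum_{y\in\mathbb F}B(y,y+\lambda)=\sum_{\substack{z\in V(\mathbb F)\\\lambda(z)=\lambda}}\prod_{i=1}^rM_{g_i}\big(y_i(z_{i-1}),y_i(z_i)\big).$$

Let $G_n$ be the same function over the extension $\mathbb F_n$ of degree $n$. Note that $|\mathbb F|m_g(0)=-1$ for $g\neq0$, and $|\mathbb F|m_0(\lambda)=|\mathbb F|1_{\lambda=0}-1$. So, simultaneously for all $n$, the function $G_n$ is a signed sum of the trace functions of $O_k(1)$ Tate twists of the sheaves in Lemma 10. By (c), these are lisse on an open set $O\subset\mathbb G_m$ that omits $O_k(1)$ points. We claim that, for a real number $a$,
$$\sum_{\lambda\in\mathbb F_n}|G_n(\lambda)|^2\ll|\mathbb F_n|^a\ \text{ for all }n\quad\Longrightarrow\quad\Theta\ll_k|\mathbb F|^{(\lfloor a\rfloor-1)/2}.\tag{6}$$

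To prove (6), write the signed sum on $O$ as $\sum n_i[\mathcal F_i]$, with distinct irreducible $\mathcal F_i$ and $n_i\ne0$. Let $w$ be the largest weight that occurs. By the trace formula, (b) and Schur's lemma, the Cesàro mean in $n$ of
$$|\mathbb F_n|^{-1-w}\sum_{\lambda\in O(\mathbb F_n)}|G_n(\lambda)|^2$$
is the sum of $n_i^2$ over the constituents of weight $w$. This is positive, so $w\le\lfloor a\rfloor-1$.

Each $\mathcal F_i$ is tame at $\infty$. Its tensor product with the Kloosterman sheaf is therefore totally wild there, and has $H^2_c=0$. By (b) and (c), the points of $O$ contribute $O_k(|\mathbb F|^{w/2})$ to $\Theta$.

At an omitted point $\lambda\in\mathbb F$, the value $G_n(\lambda)$ is a signed sum of $O_k(1)$ $n$th powers of numbers of integer weight. After cancellation these weights are at most $\lfloor a\rfloor$. Since $|m_{g_k}|\le2|\mathbb F|^{-1/2}$, this proves (6).

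Next,
$$\sum_\lambda|G(\lambda)|^2=\sum_{c\in\mathbb F}\sum_{y,y'\in\mathbb F}B(y,y')\overline{B(y+c,y'+c)}=\sum_{c\in\mathbb F}\big(\operatorname{tr}(B\,n_{-c}B^*n_c)+O(1)\big),\tag{7}$$
where $n_c$ is translation by $c$. The same identity holds over each $\mathbb F_n$. Every trace in (7) has modulus at most $|\mathbb F|+1$. So (6) applies with $a=2$, which proves the first assertion.

Suppose that $j<k$ is also isolated. Then $t_j\ne t_i$ for all $i\neq j$ with $0\le i\le k$. The trace in (7) is a cyclic trace of length $2r$. We claim that the factor $M_{g_j}$ of $B$ is isolated in it for all but $O_k(1)$ values of $c$.

Each condition for isolation says that the lower left entry of a product of Möbius matrices is nonzero. This entry is a polynomial in $c$ of degree at most $2$, so it suffices to show that it is not identically zero.

- Suppose the product joins $M_{g_j}$ to $M_{g_i}$ or $M_{g_i}^*$ with $i\ne j$. At $c=0$ it equals $(\Gamma_j^{-1}\Gamma_i)^{\pm1}$. This does not fix $\infty$, since $t_i\ne t_j$.
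- The two products joining $M_{g_j}$ to $M_{g_j}^*$ are $\Gamma_j^{-1}\Gamma_kn_{-c}\Gamma_k^{-1}\Gamma_j$ and $\Gamma_j^{-1}n_c\Gamma_j$. For $c\ne0$ their only fixed points are $\Gamma_j^{-1}t_k$ and $\Gamma_j^{-1}t_0$ respectively. Neither is $\infty$.

By the first assertion, (7) is now $O_k(|\mathbb F|^{3/2})$, and likewise over every $\mathbb F_n$. Applying (6) with $a=3/2$ gives $\Theta\ll_k1$. ∎

*Proof of Proposition 8.* Put $\gamma_i(y)=y/(1+h_{i+1}y)$, and substitute $y_i=1/x_i$ in $\Theta_p$. For a suitable $\psi$,
$$\Theta_p=\sum_{y_1,\dots,y_k\in\mathbb P^1(\mathbb F_p)\setminus\{0\}}\prod_iM_{g_i}(y_i,\gamma_iy_{i+1}).$$
Removing a restriction $y_i\ne0$ changes this by the trace of a contraction of rank at most one. Hence $\Theta_p=\Theta+O(k)$. The two definitions of an isolated index agree, so Lemma 11 applies. ∎

## 6. Closed orbits: proof of Proposition 9

Modulo prime powers, a degenerate fixed point can have many lifts, so Lemma 7 is not enough. We show that the derivative of $w_{\mathbf h}$ is well distributed modulo squarefree numbers. The higher powers are then reached through abelian extensions, which do not increase the trace on any isotypic component.

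### 6.1. Mixing

For $\sigma\mid N\mid q$ put $Y(N,\sigma)=X(N)\times\mathrm{SL}_2(\mathbb Z/\sigma)$. The maps $\alpha_h$, $\tau$ and $s_l(x,u)=(x/l,lu)$ have Jacobian determinant $1$. We lift each such map $f$ to $Y(N,\sigma)$ by $(z,\gamma)\mapsto(fz,df_z\gamma)$.

We have $s_l\tau=\tau s_l$ and $\alpha_hs_l=s_l\alpha_{lh}$. So $\ell^2(Y(N,\sigma))$ is a system, in which $D_h,K^*,U_l$ move point masses by $\alpha_h,\tau,s_l$ respectively. The operator $K^*$ kills a point mass where $\tau$ is undefined. The same holds for the quotient of $Y(N,\sigma)$ by a subgroup of $\mathrm{SL}_2(\mathbb Z/\sigma)$ acting on the right. We call all these sets *spaces*.

A space has at most $q^5$ points. On it, $A_H$ is a symmetric nonnegative matrix with row sums at most $1$. Moreover, $\operatorname{tr}A_H^k$ is the mean number of fixed points of $w_{\mathbf h}$.

**Lemma 12.** *There are absolute constants $k_0,C$ such that, on every space $Y$ of modulus $N$, all entries of $A_\infty^{k_0}$ are at most $C^{\omega(N)}/|Y|$.*

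*Proof.* By summing over fibres and using the Chinese remainder theorem, we may take $Y=Y(p^m,p^m)$. Let $\zeta_0=(1,1,I)$.

First work over $\mathbb R$. The maps $\alpha_h$ and $\beta_g$ are the Hamiltonian flows of $u$ and $x^{-2}u^{-1}$. Their iterated Poisson brackets include nonzero multiples of $x^{-3}u^{-1}$, $x^{-4}u^{-1}$ and $x^{-6}u^{-3}$. The six exponent vectors
$$(-2,-1),\ (-3,-1),\ (-4,-1),\qquad(0,0),\ (0,1),\ (-6,-3)$$
lie on no conic: the first three are collinear, and the last three are off that line and not collinear. So the $2$-jets at $(1,1)$ of the six monomials are independent.

Hence the lifts of the five nonconstant Hamiltonians give independent vector fields at $\zeta_0$. By the Chow–Rashevskii theorem, the map $\mathbf h\mapsto w_{\mathbf h}\zeta_0$ has generic rank $5$ for some absolute $k$.

Let $F\in\mathbb Z[\mathbf h]$ be the numerator of a nonzero $5\times5$ Jacobian minor. We take the minor with respect to $dx\wedge du$ times the invariant volume form on $\mathrm{SL}_2$. Its denominator is a unit wherever the map is defined.

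The set of $\mathbf h\in\mathbb Z_p^{2k}$ with $|F|_p<s$ has measure $O(s^c)$ for some $c>0$, uniformly in $p$. On the rest of the domain, fix all but the five chosen variables. The map is then $O(1)$-to-one by Bézout's theorem. By the $p$-adic change of variables formula, its image measure has density $O(1/s)$. For $E\subset Y$, take $s=(|E|/|Y|)^{1/2}$. We obtain, for uniform $\mathbf h$ mod $p^m$,
$$\mathbb P(w_{\mathbf h}\zeta_0\in E)\ll(|E|/|Y|)^{c'}\tag{8}$$
with an absolute $c'>0$.

For units $a,b$ put $t=\operatorname{diag}(a,b)$. The maps $(z,\gamma)\mapsto(tz,t\gamma t^{-1}\gamma_0)$ act transitively on the points where $x$ is a unit. They conjugate $\alpha_h$ and $\beta_g$ to $\alpha_{ah}$ and $\beta_{a^3b^2g}$. So (8) holds for every starting point.

With normalised counting measure, it follows that $A_\infty^k:L^1\to L^r$ is bounded for some absolute $r>1$. This operator is also a contraction on $L^\infty$. By interpolation it is bounded from $L^s$ to $L^{rs}$ for every $s\ge1$. A bounded power of it therefore maps $L^1$ to $L^2$ boundedly. By symmetry, the square of that power maps $L^1$ to $L^\infty$ boundedly. ∎

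We say that a family of spaces *mixes beyond* $\delta_0$ if the following holds. For every $\delta>\delta_0$ there is $k$ such that all entries of $A_{q^\delta}^k$ are at most $q^{o(1)}/|Y|$, uniformly in the family. This bound persists for larger $k$, passes to quotients with the same $N$, and gives $\operatorname{tr}A^k_{q^\delta}\le q^{o(1)}$.

**Lemma 13.** *Suppose that $\ell^2(Y)$ is an orthogonal sum of subspaces invariant under $D_h,K,K^*,U_l$, and that $\operatorname{tr}A_{q^\delta}^k\le q^{\beta+o(1)}$ uniformly on each. Then $Y$ mixes beyond $\delta+3\beta$.*

*Proof.* Let $\delta'>\delta+3\beta$. Applying Corollary 4 to each subspace gives $A_{q^{\delta'}}=A_\infty+E$ with $\|E\|\ll q^{-\eta}$. Take $n\ge5/\eta$. Expand $(A_\infty+E)^{nk_0}$, and cut each word into $n$ blocks of length $k_0$.

If some block is $A_\infty^{k_0}$, the entries of the word are at most $q^{o(1)}/|Y|$. This follows from Lemma 12, since $A_\infty$ and $E$ have norm at most $2$ on $\ell^1$ and on $\ell^\infty$. Otherwise the word has norm $O(q^{-5})$, which is $O(1/|Y|)$. ∎

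### 6.2. Squarefree moduli

In this subsection $\sigma\mid q$ is squarefree, and its prime factors exceed a large absolute constant $p_0$. Put $X=X(\sigma)$, $G=\mathrm{SL}_2(\mathbb Z/\sigma)$ and $Y=Y(\sigma,\sigma)$.

Lemma 7 gives $\operatorname{Fix}_\sigma\le C^{\omega(q)}\mathfrak b^2$. So by Lemma 6,
$$\mathbb E_{q^\delta}\operatorname{Fix}_\sigma(\mathbf h)^2\le q^{o(1)}\qquad(0<\delta\le1,\ k\ge16/\delta).\tag{9}$$
By Lemma 13, $X$ mixes beyond $0$.

Fix $0<\delta\le1$. For $z,z'\in X$ define a measure on $G$ by
$$\nu^k_{z,z'}(\gamma)=|X|\,A_{q^\delta}^k\big((z,\gamma),(z',I)\big).$$
Right invariance gives
$$\nu^{k+k'}_{z,z'}=|X|^{-1}\sum_{z''}\nu^k_{z,z''}*\nu^{k'}_{z'',z'}.\tag{10}$$

**Lemma 14.** *There is $c=c(\delta)>0$ such that, for every sufficiently large fixed $k$,*
$$\nu^k_{z,z'}(\gamma B)\le q^{o(1)}[G:B]^{-c}$$
*for all $z,z'\in X$, all $\gamma\in G$ and all subgroups $B\le G$.*

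*Proof.* **Step 1: the subgroups.** Let $d$ be the product of the primes $p\mid\sigma$ at which the projection $B_p\le\mathrm{SL}_2(\mathbb F_p)$ is proper. For $p\mid\sigma/d$, the groups $\mathrm{PSL}_2(\mathbb F_p)$ are distinct composition factors of $B$. Hence $[G:B]\le2^{\omega(\sigma)}d^3$.

For $p\mid d$, Dickson's classification shows that a subgroup of $B_p$ of index at most $120$ lies in a group $B'_p$ that is a Borel subgroup or a nonsplit torus. The quotient $\mathrm{SL}_2(\mathbb F_p)/B'_p$ has between $p$ and $p^2$ points, and a noncentral element fixes at most two of them.

Let $B'\le G$ be the preimage of $\prod_{p\mid d}B'_p$. Then $B$ is covered by $q^{o(1)}$ cosets of $B'$. Put $Z=Y/B'$, which fibres over $X$. It suffices to find $\eta=\eta(\delta)>0$ such that, for large $k$,
$$|X|\,A^k_{q^\delta}(\zeta,\zeta')\le q^{o(1)}(q^{-\eta}+d^{-1})\qquad(\zeta,\zeta'\in Z).\tag{11}$$

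**Step 2: central derivatives are rare.** Put $H=L=q^{\delta/4}$, so that $H'=HL^3=q^\delta$. Fix $k>\max(k_0,64/\delta)$. Consider the affine $\mathbb Z$-scheme of pairs $(\mathbf h,z)$ with $w_{\mathbf h}z=z$ and $(dw_{\mathbf h})_z=\pm I$.

By Lemma 12 for $Y(p,p)$, this scheme has $O(p^{2k-3})$ points over every $\mathbb F_p$. By the Lang–Weil estimate, its generic fibre has dimension less than $2k$. Hence some nonzero $\Delta\in\mathbb Z[\mathbf h]$, depending only on $k$, vanishes on the scheme.

Put $D=(\Delta(\mathbf h),\sigma)$. Above each of its fixed points in $X$, the map $w_{\mathbf h}$ has at most $2^{\omega(\sigma)}D^2$ fixed points in $Z$.

For squarefree $n$ we have
$$\mathbb P_H(n\mid\Delta)\ll C^{\omega(n)}/\min(n,H).$$
This follows by induction on the number of variables. Write $n=n'n''$, where $n'$ is the gcd of $n$ with the leading coefficient in the last variable. The last variable then lies in at most $C^{\omega(n)}$ classes mod $n''$, and $\min(n',H)\min(n'',H)\ge\min(n,H)$. Consequently
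$$\mathbb E_H\min(D,H)\le q^{o(1)}.\tag{12}$$

**Step 3: amplification on a thin set.** For functions on $Z$ define
$$\|f\|_*^2=\sum_{z\in X}\Big(\sum_{\zeta\text{ above }z}|f(\zeta)|\Big)^2.$$
Then $\|f\|\le\|f\|_*$, and $D_h,K,K^*$ are contractions for $\|\cdot\|_*$.

Let $\|f\|_*\le1$, and put $\phi=(P_{H'}-P_\infty)f$ and $R=\lceil H^{1/6}\rceil$. Let $E$ consist of the $R$ points in each fibre where $|\phi|$ is largest, or the whole fibre if it is smaller. Then $\|\phi1_{Z\setminus E}\|^2\le\|\phi\|_*^2/R\le4/R$.

Let $J$ be multiplication by the indicator function of $E^*=\bigcup_{l\in\mathcal L}s_lE$. This set has at most $LR\le H^2$ points in each fibre.

Both $\operatorname{tr}(JA_H^k)$ and $\operatorname{tr}(J(T_H^*T_H)^k)$ are mean numbers of closed orbits of $w_{\mathbf h}$ that lie in $E^*$ at one prescribed moment. So each is at most
$$q^{o(1)}\,\mathbb E_H\big[\operatorname{Fix}_\sigma(\mathbf h)\min(LR,D^2)\big]\le q^{o(1)}(LR)^{3/4}=q^{o(1)}L^{7/8}.$$
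Here we used Cauchy–Schwarz, (9), (12) and the inequality $\min(LR,D^2)^2\le(LR)^{3/2}\min(D,H)$.

Lemma 3 and (3) now give, for some $\eta=\eta(\delta)>0$,
$$|\langle(T_{H'}-T_\infty)f,f'\rangle|\ll q^{-\eta}\|f\|_*\|f'\|_* .$$
By telescoping, the same bound holds for $A_{H'}^{k_0}-A_\infty^{k_0}$.

**Step 4: conclusion.** Apply this to the columns $f,f'$ of $A_{H'}^m$ indexed by $\zeta,\zeta'$. Their $\ell^1$ norms are at most $1$. Since $X$ mixes, $\|f\|_*,\|f'\|_*\le q^{o(1)}|X|^{-1/2}$ for large $m$. By Lemma 12,
$$A_{H'}^{2m+k_0}(\zeta,\zeta')\le q^{o(1)}\big(q^{-\eta}|X|^{-1}+|Z|^{-1}\big).$$
The bound persists for higher powers. Since $|Z|\ge d|X|$, this proves (11). ∎

We now use the following theorem of Varjú [Va, Theorem 3], in the case $G=\mathrm{SL}_2(\mathbb Z/\sigma)$. It builds on Helfgott [He] and Bourgain–Gamburd–Sarnak [BGS].

> For every $\varepsilon>0$ there is $\eta>0$, independent of $\sigma$, with the following property. Let $\mu,\mu'$ be probability measures on $G$. Suppose that $\|\mu\|>|G|^{-1/2+\varepsilon}$, and that $\mu(\gamma B)<[G:B]^{-\varepsilon}$ for all $\gamma\in G$ and all proper subgroups $B$. Then $\|\mu*\mu'\|\ll_\varepsilon\|\mu\|^{1/2+\eta}\|\mu'\|^{1/2}$.

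**Lemma 15.** *The spaces $Y(\sigma,\sigma)$ mix beyond $0$.*

*Proof.* Let $k$ and $c\le1/2$ be as in Lemma 14, and fix $0<\varepsilon\le c$. Choose $\Lambda\ge1$ with $\Lambda=q^{o(1)}$ such that every $\nu=\nu^k_{z,z'}$ satisfies
$$\nu(\gamma B)\le\tfrac14\Lambda[G:B]^{-c}$$
for all subgroups $B$, including $B=G$.

Add a multiple of the uniform measure to $\nu/\Lambda$ to make a probability measure $\mu$. For a subgroup of index $i\ge2$,
$$\mu(\gamma B)\le\tfrac14i^{-c}+i^{-1}<i^{-\varepsilon}.$$
So the theorem applies to $\mu$ unless $\|\mu\|\le|G|^{-1/2+\varepsilon}$. In that case we use $\|\mu*\mu'\|\le\|\mu\|$.

Put $m_k=|G|^{-1/2}+\max_{z,z'}\|\nu^k_{z,z'}\|$. By (10),
$$m_{2k}\le q^{o(1)}\big(|G|^{-1/2+\varepsilon}+m_k^{1+\eta}\big).$$
Initially $m_k\le q^{o(1)}|G|^{-c/2}$, by Lemma 14 with $B=\{I\}$ and $B=G$. After boundedly many doublings of $k$, we therefore have $m_k\le q^{o(1)}|G|^{-1/2+\varepsilon}$. By (10) and Cauchy–Schwarz,
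$$\operatorname{tr}A^{2k}_{q^\delta}=\frac{|G|}{|X|}\sum_z\nu^{2k}_{z,z}(I)\le|G|\,m_k^2\le q^{6\varepsilon+o(1)}.$$
By Lemma 13, $Y$ mixes beyond $\delta+18\varepsilon$. Both $\delta$ and $\varepsilon$ may be taken arbitrarily small. ∎

### 6.3. Arbitrary moduli

*Proof of Proposition 9.* Fix an integer $n>15/\delta$. Given $\rho\mid q$, put
$$\sigma=\prod_{p^m\|\rho}p^{\lceil m/n\rceil},\qquad\sigma_0=\prod_{p\mid\rho,\ p>p_0}p .$$
The fibres of $Y(\sigma,\sigma)\to Y(\sigma_0,\sigma_0)$ have at most $(\sigma/\sigma_0)^5\ll q^{5/n}$ points, and fixed points map to fixed points. By Lemma 15, for each $\delta_1>0$ and large $k$, the trace of $A^k_{q^{\delta_1}}$ on $Y(\sigma,\sigma)$ is at most $q^{5/n+o(1)}$. By Lemma 13, $Y(\sigma,\sigma)$ mixes beyond $15/n$.

Let $N_i=(\rho,\sigma^i)$ and $Y_i=Y(N_i,\sigma)$. Thus $N_1=\sigma$ and $N_n=\rho$. We show by induction that each $Y_i$ mixes beyond $15/n$.

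Put $d=N_{i+1}/N_i$, so that $d\mid\sigma\mid N_i$. The group $(\mathbb Z/d)^2$ acts freely on $Y_{i+1}$ by
$$(z,\gamma)\cdot t=(z+N_i\gamma t,\ \gamma),$$
with quotient $Y_i$. This action preserves the domain of $\tau$. Since $N_{i+1}\mid N_i^2$, Taylor's formula shows that it commutes with the lifts of $\alpha_h$, $\tau$ and $s_l$.

The isotypic subspaces of $\ell^2(Y_{i+1})$ are therefore invariant. On the subspace belonging to a character $\xi$, the trace of $A_H^k$ has modulus
$$\Big|d^{-2}\sum_{\zeta\in Y_{i+1}}\sum_t\xi(t)A_H^k(\zeta\cdot t,\zeta)\Big|\le\sum_{\bar\zeta\in Y_i}A_H^k(\bar\zeta,\bar\zeta).$$
By the induction hypothesis, the right side is at most $q^{o(1)}$ when $H=q^{\delta_1}$ with $\delta_1>15/n$ and $k$ is large. Lemma 13 with $\beta=0$ completes the induction.

Thus $Y(\rho,\sigma)$ mixes beyond $15/n$, and so does its quotient $X(\rho)$. Since $\delta>15/n$, for all large fixed $k$ we have
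$$\mathbb E_{q^\delta}\operatorname{Fix}_\rho(\mathbf h)=\operatorname{tr}A^k_{q^\delta}\le q^{o(1)}.$$
This proves Proposition 9, and with it Theorems 2 and 1. ∎
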